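# Shock Development for Self-Gravitating Relativistic Fluids in Spherical Symmetry

Claude

*Autonomous unpublished manuscript*

## 1. The Transition from Smooth Flow to a Shock

In [7] Christodoulou described how smooth solutions of the relativistic Euler equations in Minkowski spacetime break down. He also posed the *shock development problem*: to continue the flow beyond its first singular point as a weak solution with a shock, which starts there with zero strength. In [10] Christodoulou and Lisibach solved this problem for a barotropic fluid in spherical symmetry. In [8] Christodoulou solved without symmetry a restricted version, which disregards the jumps of entropy and vorticity.

For non-relativistic flows, shocks were constructed from smooth data by Lebaud [15] and by Chen and Dong [4] for the $p$-system, by Yin [22] in spherical symmetry, and by Buckmaster, Drivas, Shkoller and Vicol [3] in azimuthal symmetry. Ding and Yin [11] treated strictly hyperbolic conservation laws with small data, and Chen, Wang and Xie [5] one-dimensional systems with rotation. In all these works the spacetime is fixed.

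For the Einstein–Euler equations, Rendall and Ståhl [18] proved that smooth plane symmetric solutions can break down. Smoller and Temple [20] built shocks by matching exact solutions. Groah and Temple [12] obtained spherically symmetric weak solutions of bounded variation, with a Lipschitz metric, by a Glimm scheme. For dust, where there is no pressure, Smith [19] has studied the formation of thin shells from shell crossings.

As far as we know, the shock development problem for a self-gravitating relativistic fluid with pressure has remained open. Here we solve it in spherical symmetry. An open set of smooth data leads to a non-degenerate first singularity, or pre-shock (Proposition 1.1). From every pre-shock away from the centre there issues a shock (Theorem 2.1), and the resulting solution is unique in the class described at the end of this section (Theorem 4.1). The equation of state is general, entropy is produced at the shock, the data need not be small, and the pre-shock may lie in a trapped region. The metric is $C^{1,1}$, which is optimal. The fluid variables are $C^1$ on each side of the shock; we do not study their higher regularity.

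The method is the one by which Christodoulou and Lisibach [9], following [6], constructed a phase boundary issuing from a degenerate point. The degenerate problem is approximated by regular ones, and a barrier gives these a common lifespan. The free boundary obeys a singular differential equation whose singular term has a favourable sign, and this sign determines the local form of the boundary and gives uniqueness. Singular equations for the shock curve also occur in the constructions cited above. From elsewhere we take John's wave decomposition [13], the characteristic blow-up coordinates of [1, 7], and the half-relaxed limits of [2].

Let $n>0$ be the particle density and $S$ the entropy per particle. The equation of state is a smooth function $\rho(n,S)$, with $d\rho=H\,dn+n\Theta\,dS$ and $p=nH-\rho$. We assume that the enthalpy $H$ and the temperature $\Theta$ are positive, and that the sound speed, given by $c^2=\partial_np/\partial_n\rho$, satisfies $0<c<1$. With $T=(\rho+p)u\otimes u+pg$, the equations are
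$$\mathrm{Ric}-\tfrac12Rg=8\pi T,\qquad \nabla\cdot T=0,\qquad \nabla\cdot(nu)=0.$$
Away from the centre we write
$$g=e^{2\omega}(-dt^2+dx^2)+r^2\gamma,\qquad u=e^{-\omega}(\cosh\theta\,\partial_t+\sinh\theta\,\partial_x),\tag{1.1}$$
where $\gamma$ is the metric of the unit sphere. Put
$$\begin{aligned}Q&=\big(n\cosh\theta,\ (\rho+p)\cosh\theta\sinh\theta,\ (\rho+p)\cosh^2\theta-p\big),\\ f&=\big(n\sinh\theta,\ (\rho+p)\sinh^2\theta+p,\ (\rho+p)\cosh\theta\sinh\theta\big).\end{aligned}$$
Locally $Q$ determines $(n,S,\theta)$, so that $f=f(Q)$. The conservation laws read
$$\begin{aligned}\partial_t(e^{\omega}r^2Q_1)+\partial_x(e^{\omega}r^2f_1)&=0,\\ \partial_t(e^{2\omega}r^2Q_2)+\partial_x(e^{2\omega}r^2f_2)&=e^{2\omega}r^2\big((p-\rho)\omega_x+2pr_x/r\big),\\ \partial_t(e^{2\omega}r^2Q_3)+\partial_x(e^{2\omega}r^2f_3)&=-e^{2\omega}r^2\big((p-\rho)\omega_t+2pr_t/r\big).\end{aligned}\tag{1.2}$$
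With $L=\partial_t+\partial_x$ and $\underline L=\partial_t-\partial_x$, the Einstein equations consist of the evolution equations
$$\begin{aligned}L\underline Lr&=-r^{-1}(e^{2\omega}+Lr\,\underline Lr)+4\pi re^{2\omega}(\rho-p),\\ L\underline L\omega&=r^{-2}(e^{2\omega}+Lr\,\underline Lr)-4\pi e^{2\omega}(\rho+p),\end{aligned}\tag{1.3}$$
and the constraints
$$\begin{aligned}LLr-2L\omega\,Lr&=-4\pi re^{2\omega-2\theta}(\rho+p),\\ \underline L\,\underline Lr-2\underline L\omega\,\underline Lr&=-4\pi re^{2\omega+2\theta}(\rho+p).\end{aligned}\tag{1.4}$$

We regard the components of $Z=(r,\omega,Lr,\underline Lr,L\omega,\underline L\omega)$ as independent unknowns. The first two are transported along $L$ by the third and fifth, and the last four are transported by (1.3). Then (1.2) and (1.3) form a system of balance laws
$$\partial_tU+\partial_xF(U)=G(U),\qquad U=(Q,Z),\quad F(U)=(f(Q),JZ),\tag{1.5}$$
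where $G$ is smooth and $J$ is a constant diagonal matrix with entries $\pm1$.

**Lemma 1.1.** *Let $U$ be a bounded weak solution of (1.5) near the origin, with $Z$ Lipschitz, which for $t<0$ is a smooth solution of the Einstein–Euler equations. Then near the origin $g$ is $C^{1,1}$, the Einstein equations hold almost everywhere, and the conservation laws hold in the sense of distributions.*

*Proof.* The system gives $L(\underline Lr-Z_4)=L(\underline L\omega-Z_6)=0$. Both differences vanish for $t<0$, hence everywhere. So $r,\omega\in C^{1,1}$, and (1.2), (1.3) hold.

The tensor $\mathcal E=\mathrm{Ric}-\frac12Rg-8\pi T$ is bounded. By (1.3) only its components $\mathcal E(L,L)$ and $\mathcal E(\underline L,\underline L)$ can be non-zero. Mollifying $r$ and $\omega$ shows that the contracted Bianchi identity holds in the sense of distributions. Thus $\nabla\cdot\mathcal E=0$, that is,
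$$\underline L\big(r^2\mathcal E(L,L)\big)=L\big(r^2\mathcal E(\underline L,\underline L)\big)=0.$$
Since $\mathcal E=0$ for $t<0$, the lemma follows. ∎

The eigenvalues $\lambda_j$ of $A=DF$ are $\pm1$, with multiplicity, and the three fluid speeds $\tanh\theta$ and $\tanh(\theta\pm\operatorname{artanh}c)$. Let $e_j,l_j$ be smooth dual bases of right and left eigenvectors adapted to the splitting $U=(Q,Z)$. We consider the outgoing sound speed $\lambda=\lambda_k=\tanh(\theta+\operatorname{artanh}c)$; the incoming one is obtained by reversing $x$. Along $e_k$,
$$dS=0,\qquad d\theta=c\,\frac{dn}n,\qquad d\lambda=\frac{(1-\lambda^2)\,\mathcal G}{1-c^2}\,\frac{dn}{n},\qquad \mathcal G:=c(1-c^2)+n\,\partial_nc.\tag{1.6}$$
We work near a state where $\mathcal G\ne0$, and normalize $D\lambda\cdot e_k=1$.

Write $U_x=\sum w_je_j$, $w'=(w_j)_{j\ne k}$ and $D_j=\partial_t+\lambda_j\partial_x$. Differentiate (1.5) in $x$ and apply $l_j$. The quadratic terms are $\sum(\lambda_i-\lambda_m)(\nabla_{e_m}l_j\cdot e_i)w_iw_m$, so
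$$\partial_tw_j+\partial_x(\lambda_jw_j)=\sum_{i\ne m}a_{jim}(U)w_iw_m+\sum_ma_{jm}(U)w_m,\tag{1.7}$$
where the $a_{jm}$ are linear in $G$ and $DG$. Thus $D_jw_j$ is a polynomial of degree two in $w$, *and for $j\neq k$ it contains no term $w_k^2$*. For $C^1$ solutions these equations hold in integrated form along the characteristics.

Let $x=X(t,\xi)$ be the $k$-characteristics, labelled by $\xi$, and put
$$\hat U(t,\xi)=U(t,X(t,\xi)),\qquad \mu=X_\xi>0,\qquad v=\mu w_k.$$
At fixed $\xi$ we have $X_t=\lambda$ and
$$\hat U_t=D_kU=G+\sum_{j\ne k}(\lambda-\lambda_j)w_je_j,\tag{1.8}$$
$$\mu_t=v+\mu\sum_{j\ne k}(D\lambda\cdot e_j)w_j,\qquad v_t=\mu\Big(\sum_{i\ne m}a_{kim}w_iw_m+\sum_ma_{km}w_m\Big).\tag{1.9}$$
By (1.8), $D_kU$ is bounded if and only if $w'$ is. In that case (1.9) is a linear system for $(\mu,v)$ with bounded coefficients.

Let $U$ be smooth for $t<0$. We call the origin a **pre-shock** if $X$ and $\hat U$ extend as $C^4$ functions to a rectangle $[-\delta,0]\times[-\delta,\delta]$, with $X(0,0)=0$, if $r>0$ and $\mathcal G\ne0$ at the state $U_*=\hat U(0,0)$, and if
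$$\mu=\mu_\xi=0,\qquad \mu_{\xi\xi}>0,\qquad \mu_t<0\qquad\text{at }(0,0).\tag{1.10}$$
The trace $U_0$ of $U$ on $t=0$ then has a cube root singularity. By (1.8), $w'$ is a $C^3$ function of $(t,\xi)$ on the rectangle. We put $\beta=\mu_{\xi\xi}/(6|\mu_t|^3)$, evaluated at $(0,0)$.

The next proposition, which uses standard arguments, shows that pre-shocks occur stably.

**Proposition 1.1.** *Let smooth data satisfying the constraints be given near a point at which $r>0$ and $\mathcal G\ne0$. Then there are smooth data satisfying the constraints, arbitrarily close to the given ones in $C^0$, which develop a pre-shock. So do all smooth data satisfying the constraints in a $C^6$ neighbourhood of them.*

*Proof.* Let the point be $x=0$. Let $\mathcal R(\vartheta)$ be the integral curve of $e_k$ starting from the value of the data there. Choose $\varphi\in C_c^\infty(-1,1)$ such that $\varphi'$ attains its minimum only at $0$, $\varphi'''(0)>0$, and $\nu=\int|\varphi'|$ is small.

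Add $\mathcal R(\varphi(x/\kappa))-\mathcal R(0)$ to the data; this affects only $Q$. Keep $\omega$ and $\omega_t$. By (1.3) and (1.4), the constraints are ordinary differential equations in $x$ for $r,Lr,\underline Lr$, and we solve them from $x=-\kappa$. The data change by $O(\nu+\kappa)$ in $C^0$.

After dividing $t$ and $x$ by $\kappa$, the source becomes $\kappa G$, and the data tend to $\mathcal R\circ\varphi$ in $C^6_{\rm loc}$ as $\kappa\to0$. It therefore suffices to treat the rescaled system with $\kappa\le\delta$ and smooth data within $\delta$ of $\mathcal R\circ\varphi$ in $C^6$. We work on a fixed trapezoid of determinacy of height $2/|\varphi'(0)|$, wide enough to contain the characteristics issuing from $[-2,2]$. In this proof $O(\cdot)$ may depend on $\varphi$, but $C$ does not.

For $\delta=0$ the solution is the simple wave
$$\hat U=\mathcal R(\varphi(\xi)),\qquad \mu=1+t\varphi'(\xi),\qquad v=\varphi'(\xi),\qquad w'=0.$$
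Let $Y$ be the deviation of $(\hat U,\mu,v)$ from these values. By (1.8) and (1.9), $Y_t$ is the sum of a term linear in $Y$ and of terms containing a factor $\kappa$ or $w'$. For $j\ne k$, (1.7) becomes
$$\Big(\partial_\xi+\frac{\mu}{\lambda_j-\lambda}\partial_t\Big)w_j=v\sum_{m\ne k}b_{jm}(\hat U)w_m+E_j,\tag{1.11}$$
where each term of $E_j$ is smooth in $(\hat U,\mu,v)$ and contains a factor $\kappa$ or two factors $w'$.

Take sup norms up to a time at which the solution is still smooth, and assume $\|Y\|+\|w'\|\le\delta^{1/2}$. Then $\|Y\|=O(\delta+\|w'\|)$. Integrating (1.11) in $\xi$ along the $j$-characteristics gives $\|w'\|\le C\nu\|w'\|+O(\delta)$. For small $\nu$ we get $\|Y\|+\|w'\|=O(\delta)$, which improves the assumption.

Now apply $\partial_t^i$ to (1.11), for $i=1,\dots,5$ in turn. By (1.8) and (1.9), $\partial_t^iY$ involves only lower time derivatives of $w'$. The coefficients of $\partial_t^iw'$ are bounded by $C|\varphi'|+O(\delta)$, because $v$ and $\mu_t$ equal $\varphi'+O(\delta)$. The remaining terms are $O(\delta)$ by induction. The same integration gives $\|\partial_t^iw'\|=O(\delta)$.

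Mixed derivatives follow by induction on the number of $\xi$-derivatives. Equation (1.11) expresses $\partial_\xi w'$ through quantities with fewer of them, and $\partial_\xi^mY$ solves a linear ordinary differential equation in $t$ with source and data $O(\delta)$. Hence $(Y,w')=O(\delta)$ in $C^5$.

While $\mu$ has a positive lower bound, $U_x$ is bounded and the smooth solution continues. Since $\mu$ is $C^5$-close to $1+t\varphi'(\xi)$, it reaches zero for the first time at a single point, and (1.10) holds there. The $C^5$ bounds give the required extension. The constraints propagate as in Lemma 1.1. ∎

For a function with a jump across a curve $x=s(t)$, we denote by $U^+$ and $U^-$ the traces from $x>s$ and $x<s$, and put $[U]=U^+-U^-$. At a pre-shock we have the following free boundary problem.

*Find a $C^1$ curve $x=s(t)$ issuing from the origin and, in a neighbourhood of the origin in $\{t\ge0\}$, a function $U$ equal to $U_0$ on $t=0$, with these properties. On each side of the curve, $U$ is continuous up to the boundary, is $C^1$ up to the boundary except at the origin, solves (1.5), and has $D_kU$ bounded. For $t>0$ the jump conditions and the Lax inequalities hold:*
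$$[F(U)]=s'[U],\qquad \lambda(U^+)<s'<\lambda(U^-).\tag{1.12}$$

The bound on $D_kU$ is the one that the solution already satisfies before the pre-shock. Since the null directions are faster than the shock, the state ahead of it is not known beforehand in these coordinates, and both sides must be constructed together.

## 2. Existence

Replace $x$ by $x-\lambda(U_*)t$, dilate $\xi$, and divide $t$ and $x$ by $\beta$. This subtracts a multiple of $U$ from $F$ and multiplies $G$ by a constant. We then have $\lambda(U_*)=0$ and, on $t=0$,
$$X=X_0(\xi)=\xi^3+O(\xi^4),\tag{2.1}$$
$$\mu=3\xi^2+O(|\xi|^3),\quad v=-1+O(|\xi|),\quad \lambda=-\xi+O(\xi^2),\quad w'=w'_*+O(|\xi|),\tag{2.2}$$
with $w'_*$ constant. Near $U_*$ all speeds are bounded by some $\Lambda\ge1$, and those with $j\ne k$ are bounded away from zero. We work in the trapezoid
$$\mathcal D=\{0\le t\le h^3/(4\Lambda),\ |x|\le h^3-\Lambda t\},$$
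with $h$ small. Constants are independent of $h$ and of the parameter $\varepsilon$ introduced below. We write $a\asymp b$ if $C^{-1}b\le a\le Cb$.

For $U^\pm$ near $U_*$, let $\bar A$ be the mean of $A$ over the segment joining them. It is the direct sum of a matrix with simple real eigenvalues and a constant diagonal matrix. So it has eigenvalues $\bar\lambda_j$ and left eigenvectors $\bar l_j$ which are smooth and symmetric in $U^\pm$ and reduce to $\lambda_j,l_j$ when $U^+=U^-$. Put
$$\sigma=\lambda(U^-)-\lambda(U^+).$$
Since $[F]=\bar A[U]$, the conditions (1.12) are equivalent to
$$\bar l_j\cdot[U]=0\quad(j\ne k),\qquad s'=\bar\lambda_k,\qquad \sigma>0.\tag{2.3}$$
Indeed, when $[U]$ is an eigenvector for $\bar\lambda_k$ we have $|[U]|\asymp|\sigma|$, and by symmetry
$$\bar\lambda_k=\tfrac12\big(\lambda(U^+)+\lambda(U^-)\big)+O(\sigma^2).\tag{2.4}$$

Differentiate $[F]=s'[U]$ along the shock, use (1.5), and apply $\bar l_j$, which annihilates the term $s''[U]$. This gives
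$$\bar l_j\cdot\big[(A-s')^2U_x-(A-s')G\big]=0\qquad(j\ne k).\tag{2.5}$$
We have $\bar l_j\cdot e_m(U^\pm)=\delta_{jm}+O(\sigma)$ and $\lambda(U^\pm)-s'=O(\sigma)$. Dividing by $(\bar\lambda_j-s')^2$, we can therefore write (2.5) as
$$[w_j]=c_j+\sum_{\pm,m}c^\pm_{jm}w_m^\pm,\qquad c_j,\ c^\pm_{jm}=O(\sigma),\qquad c^\pm_{jk}=O(\sigma^3),\tag{2.6}$$
with coefficients continuous in $U^\pm$.

For a shock of positive strength we use the classical theory of Li and Yu.

**Proposition 2.1** ([17]; see also [16])**.** *There is a neighbourhood $\mathcal N$ of $U_*$ with the following property. Suppose that the data take values in $\mathcal N$, are $C^1$ up to $x=0$ from either side, and satisfy (2.3) and (2.5) there. Then for a short time there is in $\mathcal D$ a unique solution with one shock satisfying (1.12), which is $C^1$ up to the shock on each side. It can be continued as long as $U$ stays in a compact subset of $\mathcal N$ and $|U_x|$ and $1/\sigma$ stay bounded.*

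Their solvability condition holds for the following reason. The $k$-characteristics run into the shock from both sides, each other family leaves it on exactly one side, and (2.3) can be solved for the components that leave. Condition (2.5) is the first order compatibility condition.

We now construct regular problems. For $0<\varepsilon\le h$, remove the labels $|\xi|<\varepsilon$ and close the gap. That is, for $\pm\xi\ge\varepsilon$ place the state $\hat U_0(\xi)=\hat U(0,\xi)$ at
$$X(0,\xi)=X_0(\xi)-X_0(\pm\varepsilon).$$
Since $\hat U_0'=ve_k+O(\xi^2)$, the state $\hat U_0(\varepsilon)$ lies within $O(\varepsilon^3)$ of the integral curve of $e_k$ through $\hat U_0(-\varepsilon)$. This curve has second order contact with the Hugoniot curve [14]. Adding a constant vector of size $O(\varepsilon^3)$ to the data on the right, we thus achieve (2.3), with $\sigma=2\varepsilon+O(\varepsilon^2)$. As $|U_x|\le C\varepsilon^{-2}$, this changes $w$ by $O(\varepsilon)$.

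Now (2.6) holds up to an error $O(\varepsilon)$. We remove this error by adding $x\chi(x/\varepsilon^3)b$ on the right, where $\chi$ is a cutoff equal to $1$ near $0$ and $b=O(\varepsilon)$ is a combination of the $e_j(U^+)$, $j\ne k$.

The resulting data satisfy the hypotheses of Proposition 2.1, and they satisfy (2.2) for $|\xi|\ge\varepsilon$. They converge to $U_0$ uniformly, and in $C^1$ away from $x=0$. We let $\varepsilon=0$ stand for the original problem.

Denote by $\xi_\pm(t)$ the labels of the $k$-characteristics that reach the shock at time $t$. The barrier functions are
$$b_\pm=\xi_\pm^2-t/2.$$
Their positivity keeps the shock away from the caustic $\mu=0$, which lies near $t=3\xi^2$. We also put
$$\psi=\varepsilon^2+t+|x|^{2/3}.$$

**Lemma 2.1.** *Let $\varepsilon\ge0$, and let $(U,s)$ be a solution on $\mathcal D\cap\{t\le t_1\}$ with values in $\mathcal N$ and $|w'|\le W$. If $h$ is small, depending on $W$, then every point other than the origin has a label $\xi\ne0$. With constants depending on $W$,*
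$$\max(\varepsilon^2,t/2)\le\xi_\pm^2\le\varepsilon^2+3t,\qquad \sigma\asymp(\varepsilon^2+t)^{1/2},\tag{2.7}$$
$$|U-U_*|\le C|\xi|,\qquad \lambda=-\xi+O(\xi^2),\qquad X=X(0,\xi)-t\xi+O(\xi^4),\tag{2.8}$$
$$\xi^2\asymp\psi,\qquad -C/\psi\le w_k<0.\tag{2.9}$$
*Moreover, along the characteristics traced back from a point $(t,x)$,*
$$\int\frac{dt}{\psi}\le C\quad(j=k),\qquad \int\frac{dt}\psi\le C(|x|+t)^{1/3}\le Ch\quad(j\ne k).\tag{2.10}$$

*Proof.* By the Lax inequalities, a $k$-characteristic traced backward cannot meet the shock at a positive time. When $\varepsilon=0$ we must exclude that it ends at the origin. If it did, so would the fan of all characteristics between it and the shock. Label these by their position at a fixed positive time. By (1.9), the corresponding $|\mu|+|v|$ is bounded above and below down to $t=0$. Since the curves meet at the origin, $\mu(0+)=0$ for almost every label, and then (1.9) gives $\mu\ge t/C$ for small $t$. So the fan has width at least $t/C$. But $D_kU$ is bounded, so $\lambda=O(t)$ on the fan and its width is $O(t^2)$. This is a contradiction.

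Thus all labels satisfy $\xi\ne0$ and $\varepsilon\le|\xi|\le2h$, and $\xi_\pm(0+)=\pm\varepsilon$. As $U$ is $C^1$ up to the shock, $\mu>0$ up to the shock. By (1.9) and (2.2), $\mu_t=-1+O(h)$, so the positivity of $\mu$ forces $t\le4\xi^2$. Integrating (1.8), (1.9) and $X_t=\lambda$ now gives (2.8) and
$$v=-1+O(|\xi|),\qquad \mu=3\xi^2-t+O(|\xi|^3).\tag{2.11}$$
In particular $\sigma=(\xi_+-\xi_-)(1+O(h))$.

Differentiate $X(t,\xi_\pm(t))=s(t)$ and use (2.4). This gives $\mu\xi_\pm'=\pm\frac12\sigma(1+O(h))$, hence
$$\mu\,(\xi_\pm^2)'=|\xi_\pm|\,(\xi_+-\xi_-)\,(1+O(h)).\tag{2.12}$$
The right side is at least $(1-Ch)\xi_\pm^2$. Wherever $b_\pm\le0$, (2.11) gives $\mu\le(1+Ch)\xi_\pm^2$, and so $b_\pm'\ge1/4$ there. If $b_\pm(t_2)\le0$ for some $t_2>0$, it follows that $b_\pm(0+)\le-t_2/4$. This contradicts $b_\pm(0+)=\varepsilon^2$. Hence $b_\pm>0$ for $t>0$.

At every point we now have $\xi^2\ge t/2$, so that $(1-Ch)\xi^2\le\mu\le4\xi^2$. By (2.12), the larger of $\xi_+^2,\xi_-^2$ has derivative at most $3$. This proves (2.7).

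By (2.8), $|x|\le C|\xi|^3$, while $|x|\ge|\xi|^3/2$ if $\xi^2\ge4(\varepsilon^2+t)$. Therefore $\xi^2\asymp\psi$, and (2.9) follows from $w_k=v/\mu$.

Along a $k$-characteristic $\xi$ is constant and $t\le2\xi^2$, which gives the first bound in (2.10). For $j\ne k$ we may use $x$ as parameter, and the second bound follows from $1/\psi\le|x|^{-2/3}$. ∎

**Lemma 2.2.** *If $h$ is small, then for every $\varepsilon\in(0,h]$ the regular problem has a solution $(U^\varepsilon,s^\varepsilon)$ on the whole of $\mathcal D$, and*
$$|w'-w'_*|\le C(\varepsilon^3+t+|x|)^{1/3}.\tag{2.13}$$

*Proof.* Put $W=|w'_*|+1$. Consider a time interval on which $|w'|\le W$ and $U$ lies in a fixed compact neighbourhood of $U_*$ inside $\mathcal N$. There Lemma 2.1 applies. For $j\ne k$, (1.7) and (2.9) give $|D_jw_j|\le C/\psi$. Since $\sigma^2|w_k^\pm|\le C$, (2.6) gives $|[w_j]|\le C\sigma$.

Trace the $j$-characteristic back to $t=0$, continuing it across the shock, which it meets at most once. Then (2.2), (2.7) and (2.10) yield (2.13). So $|w'-w'_*|+|U-U_*|\le Ch$, which improves the assumptions when $h$ is small.

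For fixed $\varepsilon$ we also have $|U_x|\le C\varepsilon^{-2}$ and $\sigma\ge\varepsilon/C$. Proposition 2.1 therefore continues the solution to all of $\mathcal D$. ∎

**Lemma 2.3.** *If $h$ is small, then along a sequence $\varepsilon\to0$ the curves $s^\varepsilon$ converge in $C^1$. On each side of the shock, in the variables $(t,x-s^\varepsilon(t))$, the functions $U^\varepsilon$ converge uniformly, and their first derivatives converge locally uniformly away from the origin.*

*Proof.* By Lemmas 2.1 and 2.2, $|\partial U^\varepsilon|\le C/\psi$ and $|U^\varepsilon-U_*|\le C\psi^{1/2}$. The Arzelà–Ascoli theorem gives a sequence along which $s^\varepsilon\to s$ and $U^\varepsilon\to U$ uniformly. By (2.3), $(s^\varepsilon)'$ also converges uniformly. On each closed side the limit is continuous, and locally Lipschitz away from the origin.

Let $P$ be a point of one closed side, other than the origin. Define $\operatorname{osc}w_j(P)$ as the difference between the largest and the smallest limit point of $w_j^\varepsilon(P_\varepsilon)$, over all sequences $P_\varepsilon\to P$ on that side. Let
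$$\alpha=\max_{j\ne k}\ \sup_P\ \operatorname{osc}w_j(P),$$
which is finite by (2.13). It suffices to show that all these oscillations vanish.

Take two sequences realizing the extreme limit points, and integrate (1.7) along the backward $j$-characteristics of each. Both families of curves converge to the backward characteristic of $U$ from $P$. This curve is unique, by the local Lipschitz bound and because any crossing of the shock is transversal. The coefficients in (1.7) and (2.6) converge, being continuous functions of $U^\varepsilon$. As $|w|\le C/\psi$, the polynomial $D_jw_j$ has Lipschitz constant $C/\psi$ in $w$.

For $j=k$ the limit curve stays away from the origin, by (2.9), and the initial values converge. Fatou's lemma gives, along this curve,
$$\operatorname{osc}w_k(P)\le C\int(\operatorname{osc}w_k+\alpha)\,\frac{dt}{\psi}.$$
By Gronwall's inequality and (2.10), $\operatorname{osc}w_k\le C\alpha$.

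For $j\ne k$ we use $x$ as parameter. The integrands are dominated by $C|x|^{-2/3}$, so Fatou's lemma applies again, and the integral contributes at most $Ch\alpha$. By (2.6), a crossing of the shock at a positive time contributes at most $C\sigma\alpha\le Ch\alpha$. The initial values contribute nothing. This is also true when the limit curve ends at the origin, because by (2.13) the values of $w^\varepsilon_j$ there tend to the same limit on both sides of the shock.

Hence $\alpha\le Ch\alpha$. For small $h$ we get $\alpha=0$, and then $\operatorname{osc}w_k=0$. Thus $U_x^\varepsilon$ converges locally uniformly away from the origin, and by (1.5) so does $U_t^\varepsilon$. ∎

We can now state the existence theorem.

**Theorem 2.1.** *Let a smooth spherically symmetric solution of the Einstein–Euler equations have a pre-shock at the origin. Then the free boundary problem has a solution. The shock is timelike, of class $C^1$, and of class $C^2$ for $t>0$. Joined to the given solution for $t<0$, this solution defines near the origin a metric of class $C^{1,1}$ which is $C^2$ off the shock. The Einstein equations hold almost everywhere, and the conservation laws hold in the sense of distributions.*

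*Proof.* The limit $(U,s)$ of Lemma 2.3 takes the data $U_0$, has the required continuity and differentiability, and solves (1.5) on each side. It satisfies (2.3), since (2.7) gives $\sigma\asymp t^{1/2}$. By (2.13) and (1.8), $D_kU$ is bounded. So $(U,s)$ solves the free boundary problem. Since $s'=\bar\lambda_k(U^-,U^+)$, the shock is $C^2$ for $t>0$, and it is timelike because $c<1$.

The conditions (2.3) include $[Z]=0$, and the components of $Z_x$ are among the $w_j$ with $j\ne k$. Hence $Z$ is Lipschitz, also for $t<0$, and it is $C^1$ off the shock. The joined function is bounded and is a weak solution of (1.5) away from the origin, hence also across it. Lemma 1.1 completes the proof. ∎

## 3. The Local Form of the Shock

**Proposition 3.1.** *In the original coordinates, every solution of the free boundary problem satisfies*
$$s'(t)=\lambda+O(t),\qquad \sigma(t)=2\sqrt{t/\beta}+O(t),\tag{3.1}$$
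$$p^--p^+=\frac{(\rho+p)\,c^2(1-c^2)}{(1-\lambda^2)\,\mathcal G}\,\sigma+O(t),\qquad S^--S^+=\frac{Hc\,(1-c^2)^3}{6\Theta\,\mathcal G^2(1-\lambda^2)^3}\,\sigma^3+O(t^2),\tag{3.2}$$
*where $\lambda$ and the coefficients are evaluated at $U_*$.*

*Proof.* We use the normalization of Section 2. For small $h$, Lemma 2.1 applies with $\varepsilon=0$. By (2.7) and (2.8),
$$\xi_\pm^3-t\xi_\pm=s+O(t^2).$$
The polynomial $\xi^3-t\xi$ vanishes at $\pm\sqrt t$, and its derivative lies in $[t/2,8t]$ when $t/2\le\xi^2\le3t$. Hence
$$\xi_\pm=\pm\sqrt t+a_\pm(t)\,\frac st+O(t),\qquad \tfrac18\le a_\pm\le2.$$
By (2.4) and (2.8), $s'=-\frac12(\xi_++\xi_-)+O(t)$. We arrive at the singular equation
$$s'=-\frac{a_++a_-}{2}\,\frac st+O(t).\tag{3.3}$$
The singular term decreases $|s|$. So $|s|'\le Ct$ almost everywhere, and $s=O(t^2)$. Then $s'=O(t)$ and $\xi_\pm=\pm\sqrt t+O(t)$. This gives (3.1).

The pressure jump follows from (1.6) and $dp=(\rho+p)c^2\,dn/n$ along $e_k$. For the entropy we use the Taub adiabat $[H^2]=(H^+/n^++H^-/n^-)[p]$, a consequence of the jump conditions [21]. Since $d(H^2)=2H\Theta\,dS+2(H/n)\,dp$, the error formula of the trapezoidal rule gives
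$$12H\Theta\,[S]=\frac{\partial^2(H/n)}{\partial p^2}\,[p]^3+O([p]^4).$$
At constant $S$ we have $\partial_p(H/n)=(1-c^{-2})/n^2$, and hence $\partial_p^2(H/n)=2\mathcal G/(c^5n^3H)$. Substituting the pressure jump gives (3.2). ∎

The fluid crosses the shock from the $+$ side to the $-$ side. By (3.2) its entropy increases there, by an amount of order $t^{3/2}$, for either sign of $\mathcal G$. The energy density jumps by an amount of order $t^{1/2}$. Since $\rho$ is determined by the curvature, no change of coordinates makes the metric $C^2$.

## 4. Uniqueness

**Theorem 4.1.** *Any two solutions of the free boundary problem with the same pre-shock data coincide in a neighbourhood of the origin. A solution defined on the trapezoid $\mathcal D$ of Section 2 coincides on all of $\mathcal D$ with the one constructed there.*

*Proof.* Let $(U^1,s_1)$ and $(U^2,s_2)$ be two solutions. Choose $h$ so small that Lemma 2.1, with $\varepsilon=0$, and Proposition 3.1 apply to both. In particular $|s_i'|\le Ct$ and $|U^i_x|\le C/\psi$. We compare the solutions on the parts of $\mathcal D$ given by
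$$\mathcal O_+=\{x\ge\max(s_1,s_2)\},\qquad \mathcal O_-=\{x\le\min(s_1,s_2)\}.$$
Put
$$V=U^1-U^2,\qquad V_j=l_j(U^1)\cdot V,\qquad \eta=s_1-s_2,\qquad N=\max_{j\ne k}\ \sup_{\mathcal O_+\cup\mathcal O_-}|V_j|.$$
Subtracting the equations gives
$$V_t+A(U^1)V_x=-\big(A(U^1)-A(U^2)\big)U^2_x+G(U^1)-G(U^2).$$
Hence, along the characteristics of $U^1$ in $\mathcal O_\pm$,
$$|D_jV_j|\le C|V|/\psi\qquad\text{for all }j.\tag{4.1}$$

We first estimate $V_k$. By (2.7) and (2.8), $\pm\lambda(U^1)\le-\frac12\sqrt t$ in $\mathcal O_\pm$, whereas $|s_i'|\le Ct$. So the backward $k$-characteristics of $U^1$ remain in $\mathcal O_\pm$. As $V=0$ on $t=0$, Gronwall's inequality with (4.1) and (2.10) gives $|V_k|\le CN$. Thus
$$|V|\le CN\qquad\text{in }\mathcal O_\pm.\tag{4.2}$$

We next estimate $\eta$. Let $V^\pm(t)$ be the value of $V$ on the inner edge of $\mathcal O_\pm$. Let $\Delta^\pm(t)$ be the difference between the $\pm$ traces of $U^1$ and $U^2$, each taken on its own shock. Then
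$$\Delta^\pm=V^\pm+\int_{s_2}^{s_1}U^i_x\,dx,\tag{4.3}$$
where $i$ is $1$ or $2$, depending on the side and on the sign of $\eta$. By (2.3) and the symmetry of $\bar\lambda_k$,
$$\eta'=q^+\cdot\Delta^++q^-\cdot\Delta^-,\qquad q^\pm=\tfrac12D\lambda(U_*)+O(h).$$
In this expression we have
$$q^\pm\cdot U^i_x=\big(\tfrac12+O(h)\big)w^i_k+O(1).$$
The first term on the right has size $1/t$, which is not integrable, but by (2.9) it is negative. As in the uniqueness proof of [9], it therefore only decreases $|\eta|$ and can be discarded. We obtain $|\eta|'\le C(N+|\eta|)$ almost everywhere. Together with (4.2), (4.3) and $|U_x^i|\le C/t$, this gives
$$|\eta|\le CtN,\qquad |\Delta^\pm|\le CN.\tag{4.4}$$

We now pass the components $V_j$, $j\ne k$, across the strip between the two shocks. Subtracting the jump conditions (2.3) of the two solutions gives
$$\bar l_j^{\,1}\cdot(\Delta^+-\Delta^-)=-(\bar l_j^{\,1}-\bar l_j^{\,2})\cdot[U^2]=O(hN).$$
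Also $l_j(U_*)\cdot U_x^i=O(h)\,w_k^i+O(1)=O(h/t)$. So (4.3) and (4.4) give
$$l_j(U_*)\cdot(\Delta^\pm-V^\pm)=O(hN).$$
The covectors $\bar l_j^{\,1}$ and $l_j(U^1)$ differ from $l_j(U_*)$ by $O(h)$. In view of (4.2) and (4.4), we conclude that
$$|V_j^+-V_j^-|\le ChN\qquad(j\ne k).\tag{4.5}$$

Finally, take a point of $\mathcal O_+\cup\mathcal O_-$ and trace back the $j$-characteristic of $U^1$, for $j\ne k$. If it reaches the strip at a positive time, restart it at that time from the opposite edge. Since $|\lambda_j|$ exceeds the speeds of both shocks, it does not return to the strip, and it reaches $t=0$, where $V=0$. By (4.1), (4.2), (2.10) and (4.5), the value of $|V_j|$ at the starting point is at most $ChN$.

Thus $N\le ChN$, and $N=0$ for small $h$. By (4.2) and (4.4), $s_1=s_2$ and $U^1=U^2$. This proves the first assertion.

For the second, uniqueness of $C^1$ solutions away from the shock extends the equality to all points of $\mathcal D$ with $t$ small. At later times the shock has positive strength, and the uniqueness in Proposition 2.1 applies. ∎

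## References

[1] S. Alinhac, *Blowup for Nonlinear Hyperbolic Equations*, Birkhäuser, 1995.

[2] G. Barles, B. Perthame, Discontinuous solutions of deterministic optimal stopping time problems, *RAIRO Modél. Math. Anal. Numér.* 21 (1987).

[3] T. Buckmaster, T. D. Drivas, S. Shkoller, V. Vicol, Simultaneous development of shocks and cusps for 2D Euler with azimuthal symmetry from smooth data, *Ann. PDE* 8 (2022).

[4] S. Chen, L. Dong, Formation and construction of shock for $p$-system, *Sci. China Ser. A* 44 (2001).

[5] Z. Chen, M. Wang, C. Xie, Shock development for one-dimensional hyperbolic systems with rotation, arXiv:2612.02089.

[6] D. Christodoulou, Self-gravitating relativistic fluids: the formation of a free phase boundary in the phase transition from soft to hard, *Arch. Ration. Mech. Anal.* 134 (1996).

[7] D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*, EMS, 2007.

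[8] D. Christodoulou, *The Shock Development Problem*, EMS, 2019.

[9] D. Christodoulou, A. Lisibach, Self-gravitating relativistic fluids: the formation of a free phase boundary in the phase transition from hard to soft, *Arch. Ration. Mech. Anal.* 222 (2016).

[10] D. Christodoulou, A. Lisibach, Shock development in spherical symmetry, *Ann. PDE* 2 (2016).

[11] M. Ding, H. Yin, Formation and construction of a shock wave for 1-D $n\times n$ strictly hyperbolic conservation laws with small smooth initial data, preprint.

[12] J. Groah, B. Temple, Shock-wave solutions of the Einstein equations with perfect fluid sources: existence and consistency by a locally inertial Glimm scheme, *Mem. Amer. Math. Soc.* 172 (2004).

[13] F. John, Formation of singularities in one-dimensional nonlinear wave propagation, *Comm. Pure Appl. Math.* 27 (1974).

[14] P. D. Lax, Hyperbolic systems of conservation laws II, *Comm. Pure Appl. Math.* 10 (1957).

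[15] M.-P. Lebaud, Description de la formation d'un choc dans le $p$-système, *J. Math. Pures Appl.* 73 (1994).

[16] T.-T. Li, *Global Classical Solutions for Quasilinear Hyperbolic Systems*, Masson/Wiley, 1994.

[17] T.-T. Li, W.-C. Yu, *Boundary Value Problems for Quasilinear Hyperbolic Systems*, Duke University Mathematics Series V, 1985.

[18] A. D. Rendall, F. Ståhl, Shock waves in plane symmetric spacetimes, *Comm. Partial Differential Equations* 33 (2008).

[19] M. Smith, Shell crossing and the dynamical formation of thin shells in the collapse of self-gravitating relativistic dust, arXiv:2611.22970.

[20] J. Smoller, B. Temple, Shock-wave solutions of the Einstein equations: the Oppenheimer–Snyder model of gravitational collapse extended to the case of non-zero pressure, *Arch. Ration. Mech. Anal.* 128 (1994).

[21] K. S. Thorne, Relativistic shocks: the Taub adiabat, *Astrophys. J.* 179 (1973).

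[22] H. Yin, Formation and construction of a shock wave for 3-D compressible Euler equations with the spherical initial data, *Nagoya Math. J.* 175 (2004).
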